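\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfd}{\mathfrak{d}}
\newcommand{\mff}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Set-theoretic complete intersection threefolds]
{On set-theoretic complete intersection threefolds in characteristic two}
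\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every three-dimensional local complete intersection in an affine space
over an algebraically closed field of characteristic two is a set-theoretic complete intersection.
In odd characteristic we obtain only a partial result.
\end{abstract}

\maketitle

\section{Introduction}

A closed subscheme of $\mbA^N$ of pure codimension $c$ is called a set-theoretic complete
intersection if its support is the common zero locus of $c$ polynomials.
A long-standing question, usually attributed to Murthy, asks whether every local complete
intersection in $\mbA^N$ has this property (see the survey \cite{LyubeznikSurvey}).
By a theorem of Boraty\'nski \cite{Boratynski}, the answer is positive when the conormal bundle is trivial.
The problem is therefore to find a scheme structure on the same set
which is again a local complete intersection and has trivial conormal bundle.

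For curves, this was done by Ferrand \cite{Ferrand} and Szpiro \cite{Szpiro} in $\mbA^3$,
and by Mohan Kumar \cite{MohanKumar} in $\mbA^N$.
In positive characteristic, Cowsik and Nori \cite{CowsikNori} used the Frobenius morphism
to treat all affine curves.
Results on surfaces were obtained by Bloch, Murthy and Szpiro \cite{BMS}
and by Lyubeznik \cite{Lyubeznik}.

In dimension at most two, the stable class of the conormal bundle is described by a line bundle and a zero-cycle.
Ferrand's construction gives control over the line bundle, and the zero-cycles form a divisible group.
Dimension three is the first case in which there is a further invariant, the second Chern class,
to which neither of these facts applies.

Our main theorem answers the question in dimension three and characteristic two.

\begin{theorem}\label{theorem:main}
Let $k$ be an algebraically closed field of characteristic two, and
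let $Z \subset \mbA^N_k$ be a local complete intersection of pure dimension three.
Then $Z$ is a set-theoretic complete intersection.
\end{theorem}

There is no condition on $N$ or on the Chern classes of $Z$. In particular, we have the following.

\begin{corollary}\label{corollary:smooth}
Let $Y$ be a smooth affine threefold over an algebraically closed field of characteristic two.
Then the image of any closed embedding $Y \to \mbA^N$ is the common zero locus of $N-3$ polynomials.
\end{corollary}

Over the algebraic closure of a finite field, we gain one dimension in codimension two.

\begin{theorem}\label{theorem:fourfold}
Every local complete intersection of pure dimension four in $\mbA^6$ over $\overline{\mathbb{F}}_2$
is a set-theoretic complete intersection.
\end{theorem}

Part of the argument is valid in every positive characteristic.

\begin{theorem}\label{theorem:odd}
Let $Y \subset \mbA^N$, with $N \ge 7$, be a smooth closed threefold
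over an algebraically closed field of characteristic $p>0$.
If $\CH^2(Y) = (p^2-1)\CH^2(Y)$, then $Y$ is a set-theoretic complete intersection.
\end{theorem}

\begin{remark}\label{remark:limits}
We do not settle the question in general.
We cannot remove the divisibility assumption in Theorem \ref{theorem:odd} when $p$ is odd,
and we prove nothing in higher dimensions beyond Theorem \ref{theorem:fourfold}.
Example \ref{example:quadric} shows how the number $p^2-1$ arises.
\end{remark}

The proof combines two constructions of multiple structures.
The first one is purely inseparable.
Up to powers of $p$, it adds a multiple of $p^2-1$ to the second Chern class.
The second one, which is special to characteristic two, multiplies the second Chern class
of a rank two bundle by twelve.
As twelve is divisible by $2^2-1$, applying the second and then the first removes this class.

Section \ref{section:pre} collects the known results which we need and introduces admissible ideals.
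The two constructions are carried out in Section \ref{section:divisor}
(Proposition \ref{proposition:divisor}) and in Section \ref{section:twelve} (Proposition \ref{proposition:twelve}).
In Section \ref{section:reduction}, we arrange that the conormal bundle is the sum of a rank two bundle
and a trivial one.
The three theorems are proved in Section \ref{section:proof}, and
Section \ref{section:example} contains examples.

\subsection*{Notation and conventions}
\begin{itemize}
\item The field $k$ is algebraically closed of characteristic $p>0$.
Rings are Noetherian, and projective modules are finitely generated and of constant rank.
For an invertible module $A$, we write $A^j$ for $A^{\otimes j}$.

\item We denote by $F$ the absolute Frobenius morphism, and by $\phi$ the endomorphism $F^*$ of $K_0$.
The Frobenius pullback of an element or a homomorphism $u$ is written $u^{(p)}$.

\item Over a regular ring, every finitely generated module $M$ has a class $[M] \in K_0$.
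We have $\phi[M] = [F^*M]$, because $F$ is flat.

\item An element of a projective module \textit{vanishes} at a point if its image in the fiber is zero.
\end{itemize}

\section{Preliminaries}\label{section:pre}

\subsection{Multiple structures}\label{subsection:structures}
Let $Y = \Spec R$ be a connected reduced closed subscheme of $\mbA^N_k$
of pure dimension $d$ and codimension $c$.
By a \textit{structure on $Y$} we mean a local complete intersection $Z \subset \mbA^N$ with $Z_{\mathrm{red}} = Y$.

Let $S$ be the completion of $k[x_1, \ldots, x_N]$ along $Y$.
It is a regular domain, and its maximal ideals are the closed points of $Y$.
Projective modules and their homomorphisms lift from $R$ to $S$, and a lift of an isomorphism is an isomorphism.
The same holds for $R/hR$ and $S/hS$, for any $h \in S$.
In particular, $K_0(S) = K_0(R)$.

For a structure $Z$ with ideal $I \subset S$, we denote by $C(Z)$
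the projective $S$-module of rank $c$ which lifts $I/I^2$.
It is unique up to isomorphism.

\begin{theorem}[Boraty\'nski \cite{Boratynski}, Serre \cite{Serre}]\label{theorem:criterion}
Let $Z \subset \mbA^N_k$ be a local complete intersection of pure codimension $c$.
Assume that the conormal bundle of $Z$ is trivial, or that $c=2$ and its determinant is trivial.
Then $Z$ is a set-theoretic complete intersection.
\end{theorem}

Both statements use the Quillen--Suslin theorem.
Structures on different connected components can be chosen independently,
and the assumptions of Theorem \ref{theorem:criterion} can be checked on each component.
Thus, nothing is lost by taking $Y$ connected.

\subsection{Projective modules}
\begin{theorem}[Serre, Bass \cite{Bass}, Suslin \cite{SuslinCancellation}]\label{theorem:stability}
Let $B$ be a finitely generated $k$-algebra of dimension at most $n$, and $P$ a projective $B$-module of rank $r$.
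\begin{enumerate}
\item If $r > n$, then every invertible $B$-module is a direct summand of $P$.
\item If $r \ge n$ and $[P] = r$ in $K_0(B)$, then $P$ is free.
\end{enumerate}
\end{theorem}

Let $T(R) \subset K_0(R)$ be the subgroup generated by the classes of the smooth closed points of $Y$.
For a projective module $P$ of rank $d$, set $e(P) = \sum_i (-1)^i [\wedge^i P]$.

\begin{theorem}[Murthy \cite{Murthy}, Krishna \cite{Krishna}]\label{theorem:murthy}
Assume that $d \ge 3$. Then the following hold.
\begin{enumerate}
\item The group $T(R)$ is divisible.
\item For a projective $R$-module $P$ of rank $d$, we have $e(P) \in T(R)$.
If $e(P)=0$, then $P$ has a free direct summand of rank one.
\item If $k = \overline{\mathbb{F}}_p$, then $T(R) = 0$.
\end{enumerate}
\end{theorem}

Murthy proved the splitting in (2) when $T(R)$ has no $(d-1)!$-torsion,
and Krishna showed that $T(R)$ is always torsion free.
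For (3), see \cite{KrishnaSrinivas}.

The next remark is the only general position statement that we use.

\begin{remark}\label{remark:general}
Let $P$ and $Q$ be projective $S$-modules of ranks $a$ and $b$, and
let $W$ be a finite-dimensional $k$-subspace which generates $\Hom(P,Q)$.
For a general element of $W$, the points of $Y$ where its rank is at most $r$
form a set of dimension at most $d-(a-r)(b-r)$.
This follows by counting dimensions in $W \times Y$, since $W$ maps onto each closed fiber of $\Hom(P,Q)$.
\end{remark}

\subsection{Admissible ideals}
Let $B$ be a regular ring and $C$ a projective $B$-module of rank $c$.
Let $\mfm \subset \Sym C$ be the ideal generated by $C$.
We call an ideal $J \subset \Sym C$ \textit{admissible} if $\sqrt{J} = \mfm$ and the $B$-module
\[
C_J = J/\mfm J
\]
is locally generated by $c$ elements.
By Nakayama's lemma, $J$ is then a local complete intersection of height $c$.
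Hence, $C_J$ is projective of rank $c$.
Admissibility may be checked after a faithfully flat base change to a regular ring.

\begin{remark}\label{remark:saturated}
An admissible ideal $J$ is unmixed, so its associated primes are the minimal primes of $\mfm$.
Therefore, $J = J[1/h] \cap \Sym C$ for every nonzerodivisor $h \in B$.
We also note that contracting an ideal from $(\Sym C)[1/h]$ to $\Sym C$ commutes with flat base change.
\end{remark}

We write $C \rightsquigarrow C'$ if $C'$ is obtained from $C$, up to isomorphism,
by finitely many steps of the form $C \mapsto C_J$.
The Frobenius power of $\mfm$ gives $C \rightsquigarrow F^*C$.
For an invertible module $L$, the ideal $\mfm^2$ gives $L \rightsquigarrow L^2$.
If $C \rightsquigarrow C'$, then $C \oplus P \rightsquigarrow C' \oplus P$ for any projective module $P$,
as we see by adding $P$ to the generators of the ideals.
The step $L \oplus P \rightsquigarrow L^2 \oplus P$ is Ferrand's construction.

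\begin{lemma}\label{lemma:transfer}
Let $Z$ be a structure on $Y$, and assume that $C(Z) \rightsquigarrow C'$ over $S$.
Then $C' \cong C(Z')$ for some structure $Z'$ on $Y$.
\end{lemma}
\begin{proof}
Set $C = C(Z)$. It is enough to treat the case $C' = C_J$.
Lift $C \to I/I^2$ to a surjection $C \to I$, and extend it to an $S$-algebra homomorphism $\Sym C \to S$.
The image $I'$ of $J$ lies between $I$ and a power of $I$,
so it defines a closed subscheme $Z' \subset \mbA^N$ with support $Y$.
We have a surjection $C_J \to I'/II'$.
Hence, $I'$ is locally generated by $c$ elements, and $Z'$ is a structure on $Y$.
The induced surjection $C_J \otimes R \to I' \otimes R$ is an isomorphism,
since both sides are projective of rank $c$.
\end{proof}

\section{Modification along a divisor}\label{section:divisor}

The construction of this section works in every positive characteristic.
It starts from a line bundle which is defined only on a divisor.

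\begin{proposition}\label{proposition:divisor}
Let $B$ be a regular domain of characteristic $p$, let $h \in B$ be nonzero, and
let $A$ be an invertible $B/hB$-module.
Let $C$ be a projective $B$-module such that $A \oplus A^p$ is a direct summand of $C/hC$.
Then there exist an admissible ideal $J \subset \Sym C$ and an integer $n \ge 1$ such that
\[
[C_J] = \phi^n \bigl( [C] + (\phi-1)[A] \bigr) \quad \text{in } K_0(B).
\]
\end{proposition}

We first write down the ideal in the formal neighborhood of the divisor.
To globalize it, we factor the map which defines it into pieces whose parameters are subject to no relations,
and then we approximate these parameters.
The factorization is modeled on Suslin's treatment of transvections in \cite{SuslinSL}.

\begin{proof}
If $h$ is a unit, we take the Frobenius power of $\mfm$, so assume that it is not.
Let $\widehat{B}$ be the $h$-adic completion of $B$, which is a regular ring.
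We lift $A$ to an invertible $\widehat{B}$-module $L$, and we lift the given splitting to
\[
\widehat{C} = C \otimes \widehat{B} = L \oplus L^p \oplus C_0.
\]
Locally on $\Spec \widehat{B}$, let $x$ be a generator of the first summand,
$y$ the generator of the second summand given by $x^{\otimes p}$, and $z = (z_j)$ a basis of $C_0$.
We regard these as coordinates on the dual bundle $\widehat{C}^{\vee}$.

\vspace{2mm}
\noindent
\textbf{\underline{Step 1.}}\ \
Let $V$ be a vector bundle and $\Phi \colon V \to F^*V$ a linear map.
Consider the morphism of total spaces
\[
\theta_\Phi \colon V \longrightarrow F^*V, \qquad v \longmapsto v^{(p)} + \Phi v.
\]
If $\Psi \colon V \to F^*V$ is linear and $\Psi^{(p)} \Phi = 0$, then expanding both sides gives
\begin{equation}\label{equation:composition}
\theta_{\Psi^{(p)}} (\theta_\Phi (v)) = \theta_{\Phi+\Psi}(v)^{(p)}.
\end{equation}
Suppose that $\Phi^{(p)}\Phi = 0$. Taking $\Psi = -\Phi$, we see that $\theta_\Phi(v) = 0$ implies $v^{(p^2)} = 0$.
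Thus, the preimage of the zero section under $\theta_\Phi$ is, as a set, the zero section.

For a section $u$ of $V$ and an alternating form $\omega$ on $V$, define
\[
\Phi(u,\omega) \colon v \longmapsto \omega(u,v)\, u^{(p)}.
\]
Since $\omega(u,u)=0$, this map satisfies $\Phi^{(p)}\Phi = 0$ for every choice of $u$ and $\omega$.

\vspace{2mm}
\noindent
\textbf{\underline{Step 2.}}\ \
Take $V = \widehat{C}^\vee = L^{-1} \oplus L^{-p} \oplus C_0^\vee$.
Let $\Phi_0$ map the second summand of $V$ identically onto the first summand $F^*L^{-1} = L^{-p}$ of $F^*V$,
and let it be zero on the other summands.
Then $\Phi_0^{(p)}\Phi_0 = 0$.
For $u \in L^{-1}$ and $\omega \in L \otimes L^p \subset \wedge^2 \widehat{C}$, we have
\[
\Phi(u,\omega) = \langle \omega, u^{\otimes (p+1)} \rangle\, \Phi_0.
\]
Choose generators $u_1, \ldots, u_n$ of $L^{-1}$.
Their $(p+1)$-th tensor powers generate $L^{-p-1}$,
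so there exist $\omega_i \in L \otimes L^p$ with $\sum_i \Phi(u_i, \omega_i) = \Phi_0$.
Over $\widehat{B}[1/h]$, set $\Phi_i = h^{-p}\Phi(u_i,\omega_i)$ and
\begin{equation}\label{equation:Theta}
\Theta = \theta_{\Phi_n^{(p^{n-1})}} \circ \cdots \circ \theta_{\Phi_2^{(p)}} \circ \theta_{\Phi_1}
\colon V \longrightarrow F^{n*}V.
\end{equation}
Put $q = p^{n-1}$.
All the $\Phi_i$ are multiples of $\Phi_0$.
Hence, \eqref{equation:composition} and induction give $\Theta(v) = \theta_{h^{-p}\Phi_0}(v)^{(q)}$.
In other words, the components of $\Theta$ along the three summands are
\[
g_1 = (x^p + h^{-p}y)^q, \qquad g_2 = y^{pq}, \qquad g_3 = (z_j^{pq})_j.
\]
Define
\begin{equation}\label{equation:lambda}
\lambda_1 = h^{pq} g_1, \qquad \lambda_2 = g_1^p - h^{-p^2q} g_2, \qquad \lambda_3 = g_3.
\end{equation}
These expressions have no denominators. Indeed,
$\lambda_1 = (h^p x^p + y)^q$ and $\lambda_2 = x^{p^2q}$.

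\vspace{2mm}
\noindent
\textbf{\underline{Step 3.}}\ \
For a large integer $M$, choose $u_i' \in C^\vee$ and $\omega_i' \in \wedge^2 C$
congruent to $u_i$ and $\omega_i$ modulo $h^M$.
Using them in \eqref{equation:Theta}, we obtain a morphism
$\Theta' \colon C^\vee \to F^{n*}C^\vee$ defined over $B[1/h]$.
By Step 1, the ideal $J_h \subset (\Sym C)[1/h]$ generated by its components is admissible.
These components identify $J_h/\mfm J_h$ with $(F^{n*}C)[1/h]$.
Set
\[
J = J_h \cap \Sym C.
\]
Let $g_1', g_2', g_3'$ be the components of $\Theta'$ over $\widehat{B}[1/h]$,
and define $\lambda_1', \lambda_2', \lambda_3'$ from them by \eqref{equation:lambda}.

\begin{claim}\label{claim:generators}
If $M$ is sufficiently large, then $\lambda_1', \lambda_2', \lambda_3'$ locally generate $J \otimes \widehat{B}$,
and this ideal is admissible.
\end{claim}
\begin{proof}
We work on the members of a finite trivializing cover of $\Spec \widehat{B}$.
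The coefficients of the $\lambda_j'$ are given by fixed polynomials in $h^{-1}$
and in the coordinates of the $u_i'$ and $\omega_i'$.
For $M \gg 0$, they therefore have no denominators, and $\lambda_j' \equiv \lambda_j$ modulo $h$.

Let $K \subset \mfm$ be the ideal generated by the $\lambda_j'$.
Modulo $h$, it is generated by $y^q$, $x^{p^2q}$ and the $z_j^{pq}$.
After inverting $h$, the equations \eqref{equation:lambda} can be solved for the $g_j'$,
so $K[1/h]$ is the extension of $J_h$.
Thus, $\sqrt{K} = \mfm$.
The number of generators of $K$ is the rank of $C$, so $K$ is admissible.
By Remark \ref{remark:saturated}, it coincides with $J \otimes \widehat{B}$.
\end{proof}

The map $B \to B[1/h] \times \widehat{B}$ is faithfully flat, and hence $J$ is admissible.
We view $C_J$ as a submodule of $(F^{n*}C)[1/h]$.
The element $(g_1')^p$ lies in the extension of $\mfm J_h$, so Claim \ref{claim:generators} gives
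\[
C_J \otimes \widehat{B} = h^{p^n} L^{p^n} \oplus h^{-p^{n+1}} L^{p^{n+1}} \oplus F^{n*}C_0.
\]
Both $C_J$ and $F^{n*}C$ contain $h^r F^{n*}C$ for $r \gg 0$.
The two quotients are killed by a power of $h$, so they can be computed over $\widehat{B}$.
We conclude that
\begin{align*}
[C_J] - \phi^n[C]
&= \bigl[ L^{p^{n+1}}/h^{p^{n+1}} L^{p^{n+1}} \bigr] - \bigl[ L^{p^n}/h^{p^n} L^{p^n} \bigr] \\
&= \phi^{n+1}[A] - \phi^n[A]. \qedhere
\end{align*}
\end{proof}

In rank at least four, the splitting assumption is automatic on a threefold.

\begin{corollary}\label{corollary:divisor}
In the setting of Subsection \ref{subsection:structures}, assume that $d=3$.
Let $C$ be a projective $S$-module of rank at least four, and
let $\eta \in K_0(S)$ have rank zero and trivial determinant.
Then $C \rightsquigarrow C'$, where $[C'] = \phi^n([C] + (\phi-1)\eta)$ for some $n \ge 1$.
\end{corollary}
\begin{proof}
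By Theorem \ref{theorem:stability} (1), we can write $\eta = [P]-3$,
where $P$ has rank three and trivial determinant.
By Remark \ref{remark:general}, a general map $S^3 \to P$ has rank at least two at every point,
and its determinant $h$ vanishes on no component of $Y$.
Its cokernel $A$ is an invertible $S/hS$-module with $[A] = \eta$.
Since $\dim R/hR \le 2$, two applications of Theorem \ref{theorem:stability} (1)
show that $A \oplus A^p$ is a direct summand of $C/hC$.
Now apply Proposition \ref{proposition:divisor}.
\end{proof}

\section{A structure of multiplicity twelve}\label{section:twelve}

Throughout this section, $B$ is a regular domain of characteristic two.
Let $C$ be a projective $B$-module of rank two, together with an isomorphism $\det C \cong L^2$ for some invertible module $L$.
Suppose that we are given
\[
\beta \in C \otimes L^{-3}, \qquad \delta \in C \otimes L^{-8},
\]
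which have no common zero, and such that $\eps = \beta \wedge \delta \in L^{-9}$ is nonzero.
Using the multiplication of $\Sym C$, set
\[
f = \delta^3 + \eps^2\beta^2 \in \Sym C \otimes L^{-24}, \qquad g = \beta^4 \in \Sym C \otimes L^{-12}.
\]
Let $J \subset \Sym C$ be the ideal which is given by $(f,g)[1/\eps] \cap \Sym C$
wherever $L$ is trivialized.
These formulas were found by examining Tango's rank two bundle on $\mbP^5$ \cite{Tango},
but no property of that bundle is used below.

\begin{proposition}\label{proposition:twelve}
With this notation, the following hold.
\begin{enumerate}
\item The ideal $J$ is admissible, and $\det C_J$ is trivial.
\item Assume that $L = B$ and that the zero locus of $\delta$ has codimension at least two.
Set $\xi = [C]-2$. Then $[C_J] - 2 = 12\xi$ and $\phi(\xi) = 4\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Where $\eps$ is invertible, $\beta$ and $\delta$ are linearly independent, so the radical of $(f,g)$ is $\mfm$.
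To describe $J$, we work locally on $\Spec B$ and trivialize $L$.
One of $\beta$ and $\delta$ is then part of a basis.
We denote the class in $C_J$ of an element of $J$ by a bar.

\vspace{2mm}
\noindent
\textbf{\underline{Case 1.}}\ \
Assume that $C$ has a basis $s,t$ with $s \wedge t = 1$ and $\delta = s$.

Then $\beta = bs + \eps t$ for some $b \in B$, and $f = s^3 + \eps^2 b^2 s^2 + \eps^4 t^2$. We have
\[
(s + \eps^2b^2) f = s^4 + \eps^4 (st^2 + b^2\beta^2).
\]
Substituting this into $g = b^4s^4 + \eps^4t^4$, we get
\[
g = b^4(s+\eps^2b^2) f + \eps^4 g_1, \qquad \text{where } g_1 = t^4 + b^4st^2 + b^6\beta^2.
\]
Thus, $(f,g_1)$ agrees with $(f,g)$ after inverting $\eps$.
At a point where $\eps = 0$, the equation $f=0$ forces $s=0$, and then $g_1=0$ forces $t=0$.
Hence, $(f,g_1)$ is admissible, and it equals $J$ by Remark \ref{remark:saturated}.
In this case, $\bar f$ vanishes nowhere, and $\bar f \wedge \bar g = \eps^4\, \bar f \wedge \bar g_1$.

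\vspace{2mm}
\noindent
\textbf{\underline{Case 2.}}\ \
Assume that $C$ has a basis $s,t$ with $s \wedge t = 1$ and $\beta = s$.

Then $\delta = as + \eps t$ for some $a \in B$. Set
\[
g_2 = s^2 + \delta t^2 + a^2t^4, \qquad g_3 = t^6, \qquad \rho = \eps^2 + a^2\delta.
\]
The ideal $(g_2,g_3)$ is admissible.
From $\delta^2 = a^2s^2+\eps^2t^2$ we obtain
\[
\delta^2 = a^2g_2 + \rho t^2 + a^4t^4, \qquad f = \rho s^2 + \eps^2\delta t^2.
\]
It follows that
\begin{align*}
f &= \rho g_2 + a^2t^2(\delta^2 + \rho t^2) = (\rho + a^4t^2)\, g_2 + a^6 g_3, \\
g &= g_2^2 + t^4(\delta^2 + a^4t^4) = (g_2 + a^2t^4)\, g_2 + \rho\, g_3.
\end{align*}
The determinant of this system is congruent to $\eps^4$ modulo $\mfm$.
After inverting $\eps$, both $(f,g)$ and $(g_2,g_3)$ have radical $\mfm$, so they coincide.
By Remark \ref{remark:saturated}, we have $J = (g_2,g_3)$. Moreover,
\begin{equation}\label{equation:fbar}
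\bar f = \eps^2 \bar g_2 + a^6 \bar g_3, \qquad \bar g = \eps^2 \bar g_3.
\end{equation}

\vspace{2mm}
The two cases show that $J$ is admissible.
They also show that $\bar f \wedge \bar g \in \det C_J \otimes L^{-36}$
has the same divisor as $\eps^4 \in L^{-36}$.
This proves (1).

We turn to (2).
Let $\mfd$ and $\mff$ be the ideals of the zero schemes of $\delta \in C$ and $\bar f \in C_J$.
By Case 1 and \eqref{equation:fbar}, they have the same radical.
Both $C$ and $C_J$ have trivial determinant, so the Koszul resolutions give
\[
[B/\mfd] = 2 - [C] = -\xi, \qquad [B/\mff] = 2 - [C_J].
\]
We may assume that $\mfd \ne B$.
Localizing at the multiplicative set $1+\mfd$ does not change modules killed by a power of $\mfd$.
After this localization $\beta$ vanishes nowhere, so a basis as in Case 2 exists globally.
Then $a,\eps$ is a regular sequence, and
\[
\mfd = (a,\eps), \qquad \mff = (a^6,\eps^2), \qquad F^*(B/\mfd) = B/(a^2,\eps^2).
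\]
Hence, $B/\mff$ and $F^*(B/\mfd)$ are successive extensions of twelve and four copies of $B/\mfd$, respectively.
\end{proof}

\section{Reduction to rank two}\label{section:reduction}

We return to the setting of Subsection \ref{subsection:structures}, with $d=3$ and with $p$ arbitrary.
Let $\lambda^i$ and $\gamma^i$ be the usual operations on $K_0(R)$.
For a projective module $P$ of rank three, we have
\begin{equation}\label{equation:gamma}
\gamma^3([P]-3) = \lambda^3([P]-1) = -e(P).
\end{equation}
The following lemma is standard.

\begin{lemma}\label{lemma:points}
Let $\eta \in T(R)$, and let $\xi \in K_0(R)$ have rank zero.
Then $\eta$ has trivial determinant, $\phi(\eta) = p^3\eta$, and $\gamma^3(\xi+\eta) = \gamma^3(\xi) + 2\eta$.
\end{lemma}
\begin{proof}
Since $\xi$ is arbitrary, we may assume that $\eta$ is the class of a smooth closed point $y$.
Its determinant is trivial away from $y$, and the trivialization extends over $y$.
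The Frobenius pullback of $y$ has length $p^3$, which gives the second assertion.

The Grothendieck group of perfect complexes supported at $y$ is infinite cyclic, with zero multiplication.
It carries $\lambda$-operations, and the Adams operation $\psi^j$ acts on it by $j^3$ \cite{GilletSoule}.
By Newton's formulas, $\lambda^j(\eta) = (-1)^{j-1}j^2\eta$ for $j \ge 1$.
Thus, each $\gamma^j(\eta)$ with $j \ge 1$ is a multiple of $\eta$, and
\[
\gamma^3(\eta) = \lambda^3(\eta) + 2\lambda^2(\eta) + \eta = 2\eta.
\]
The product of $\eta$ with any class of rank zero vanishes,
so the last assertion follows from the addition formula for $\gamma^3$.
\end{proof}

\begin{proposition}\label{proposition:reduction}
Assume that $d=3$ and $c \ge 3$, and let $Z$ be a structure on $Y$.
Then $C(Z) \rightsquigarrow C \oplus S^{c-2}$ for some projective module $C$ of rank two.
\end{proposition}
\begin{proof}
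First, assume that $c=3$.
By the self-intersection formula, $e(C(Z))$ is the restriction to $Y$ of the class of $\mathcal{O}_Z$ in $K_0(\mbA^6) = \mbZ$.
This class is zero, so Theorem \ref{theorem:murthy} (2) applies to $C(Z)$ itself.

Next, assume that $c \ge 4$. Set $\xi = [C(Z)] - c$.
By Theorem \ref{theorem:stability} (1), every projective module of rank $c$
is the sum of a module of rank three and a free module.
Hence, $\gamma^3(\xi) \in T(R)$ by \eqref{equation:gamma} and Theorem \ref{theorem:murthy} (2).
Since $T(R)$ is divisible, there exists $\eta \in T(R)$ with
\[
\gamma^3(\xi) + 2(p^3-1)\eta = 0.
\]
Corollary \ref{corollary:divisor} gives $C(Z) \rightsquigarrow P \oplus S^{c-3}$, where $P$ has rank three and
\[
[P] - 3 = \phi^n \bigl( \xi + (p^3-1)\eta \bigr).
\]
As $\phi$ commutes with $\gamma^3$, Lemma \ref{lemma:points} shows that $e(P) = 0$.
Therefore, $P$ has a free direct summand of rank one.
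\end{proof}

\section{Proof of Theorem \ref{theorem:main}}\label{section:proof}

We now combine Proposition \ref{proposition:divisor} and Proposition \ref{proposition:twelve}.
In each of the proofs below, we treat one connected component at a time,
and we use the notation of Subsection \ref{subsection:structures}.

\begin{proposition}\label{proposition:ranktwo}
Assume that $p=2$ and $d=3$, and that $Y$ admits a structure.
Let $C$ be a projective $S$-module of rank two. Then the following hold.
\begin{enumerate}
\item $C \rightsquigarrow C_1$ for some $C_1$ with trivial determinant.
\item $C \oplus S \rightsquigarrow S^3$.
\end{enumerate}
\end{proposition}
\begin{proof}
After replacing $C$ by $F^*C$, we have $\det C \cong L^2$ for some $L$.
By Remark \ref{remark:general}, a general map $(\beta,\delta) \colon L^3 \oplus L^8 \to C$
has positive rank at every point and has nonzero determinant.
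Hence, (1) follows from Proposition \ref{proposition:twelve} (1).

To prove (2), we may therefore assume that $\det C = S$.
Take a general map $(\beta,\delta) \colon S^2 \to C$, with determinant $\eps$.
It has positive rank at every point, $\dim R/\eps R \le 2$, and
the zero locus of $\delta$ on $Y$ has dimension at most one.
Since $Y$ is locally cut out in $\Spec S$ by $c$ equations,
the zero locus of $\delta$ in $\Spec S$ has dimension at most $c+1 = N-2$.
Set $\xi = [C]-2$.
Proposition \ref{proposition:twelve} (2) gives $C \rightsquigarrow C_2$ with
\[
[C_2] = 2 + 12\xi, \qquad \phi(\xi) = 4\xi.
\]

If $\eps$ is a unit, then $C$ is free and we are done.
Otherwise, set $D = S/\eps S$.
The cokernel $A$ of $(\beta,\delta)$ is an invertible $D$-module, and its class in $K_0(S)$ is $\xi$.
Since $\Tor_1^S(A,D) \cong A$, we have an exact sequence of projective $D$-modules
\[
0 \longrightarrow A \longrightarrow D^2 \longrightarrow C/\eps C \longrightarrow A \longrightarrow 0.
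\]
It shows that $\xi$ restricts to zero in $K_0(D)$, and that $D^2 \cong A \oplus A^{-1}$.
Hence, $([A]-1)^2 = 0$ in $K_0(D)$, and so
\begin{equation}\label{equation:powers}
[A^j] = 1 + j([A]-1) \quad \text{in } K_0(D)
\end{equation}
for every $j \in \mbZ$.
The class of $D$ in $K_0(S)$ is zero.
Therefore, the class of $A^{-4}$ in $K_0(S)$ is $-4\xi$.

The restriction of $C_2 \oplus S$ to $D$ has class $3$ in $K_0(D)$.
By \eqref{equation:powers}, so does $A^{-4} \oplus A^{-8} \oplus A^{12}$.
Both modules are free by Theorem \ref{theorem:stability} (2), and thus they are isomorphic.
We can now apply Proposition \ref{proposition:divisor} to $C_2 \oplus S$,
with $h = \eps$ and with the invertible module $A^{-4}$.
We get $C_2 \oplus S \rightsquigarrow C_3$, where
\[
[C_3] = \phi^n \bigl( 3 + 12\xi + (\phi-1)(-4\xi) \bigr) = \phi^n(3 + 12\xi - 12\xi) = 3.
\]
By Theorem \ref{theorem:stability} (2), the module $C_3$ is free.
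\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
The case $c \le 1$ is clear.
If $c=2$, then Proposition \ref{proposition:ranktwo} (1) and Lemma \ref{lemma:transfer}
give a structure whose conormal bundle has trivial determinant.
If $c \ge 3$, then Proposition \ref{proposition:reduction} and Proposition \ref{proposition:ranktwo} (2) give
\[
C(Z) \rightsquigarrow (C \oplus S) \oplus S^{c-3} \rightsquigarrow S^c,
\]
and Lemma \ref{lemma:transfer} gives a structure with trivial conormal bundle.
In both cases, we conclude by Theorem \ref{theorem:criterion}.
\end{proof}

Corollary \ref{corollary:smooth} is a special case, as a smooth closed subvariety of $\mbA^N$ is a local complete intersection.

\begin{proof}[Proof of Theorem \ref{theorem:fourfold}]
Let $Z$ be the given structure. Set $C = F^*C(Z)$ and $L = \det C(Z)$.
By Theorem \ref{theorem:murthy} (2) and (3), the rank four module
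$(C \otimes L^{-3}) \oplus (C \otimes L^{-8})$ has a nowhere vanishing element $(\beta,\delta)$.
This property is preserved if we add to one component the image of the other under a homomorphism.
Fix a closed point $y \in Y$.
By one such operation we make $\delta$ nonzero at $y$,
and by a second one we make $\beta$ independent of $\delta$ at $y$.
Then $\eps \ne 0$.
The theorem follows from Proposition \ref{proposition:twelve} (1), Lemma \ref{lemma:transfer}
and Theorem \ref{theorem:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:odd}]
Here $c \ge 4$.
By Theorem \ref{theorem:stability} (1), we can write $C(Y) = L \oplus P$ with $L = (\det C(Y))^{-1}$.
Then $C(Y) \rightsquigarrow C = L^2 \oplus P$, and $\det C$ is trivial.

Let $G \subset K_0(Y)$ be the group of classes of rank zero and trivial determinant.
As $Y$ is smooth, $G$ is generated by the classes of curves and points, and $G/T(R)$ is a quotient of $\CH^2(Y)$.
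The endomorphism $\phi-1$ acts on $G/T(R)$ by $p^2-1$, and on the divisible group $T(R)$ by $p^3-1$.
By our assumption, it is surjective on $G$.
Choose $\eta \in G$ with $(\phi-1)\eta = c - [C]$.
Corollary \ref{corollary:divisor} gives $C \rightsquigarrow C'$ with $[C'] = c$,
and $C'$ is free by Theorem \ref{theorem:stability} (2).
We conclude by Lemma \ref{lemma:transfer} and Theorem \ref{theorem:criterion}.
\end{proof}

\section{Examples}\label{section:example}

In Corollary \ref{corollary:smooth}, the polynomials cannot in general be chosen to generate the ideal of $Y$.

\begin{example}
Let $Y$ be the complement of a smooth divisor of type $(1,1)$ in $\mbP^1 \times \mbP^2$.
Then $\Pic Y \cong \mbZ$ is generated by the canonical bundle.
Hence, the conormal bundle of $Y$ is nontrivial for every closed embedding into an affine space.
\end{example}

The structure of Section \ref{section:twelve} is not locally trivial over the base.

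\begin{example}
In Proposition \ref{proposition:twelve}, the fiber of $J$ is $(s^3,t^4)$ at a zero of $\beta$,
and it is $(s^2,t^6)$ at a zero of $\delta$.
At a point where $\eps \ne 0$, it is $(\delta^3+\eps^2\beta^2, \beta^4)$.
All of these ideals have colength twelve.
\end{example}

The last example explains the difficulty mentioned in Remark \ref{remark:limits}.

\begin{example}\label{example:quadric}
Let $B$ be the coordinate ring of the smooth four-dimensional quadric
\[
x_1y_1 + x_2y_2 = z(1-z).
\]
Then $\Pic B = 0$, and $K_0(B) = \mbZ \oplus \mbZ\tau$, where $\tau$ is the class of the plane $x_1=x_2=z=0$.
We have $\phi(\tau) = p^2\tau$.
Therefore, Frobenius powers, Ferrand's construction and Proposition \ref{proposition:divisor}
all preserve the coefficient of $\tau$ modulo $p^2-1$.
Some other construction is needed to change this residue.
Proposition \ref{proposition:twelve} provides one for $p=2$, and we have no analogue of it for odd $p$.
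\end{example}

\begin{thebibliography}{99}

\bibitem{Bass}
H.~Bass, \emph{$K$-theory and stable algebra},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{22} (1964), 5--60.

\bibitem{BMS}
S.~Bloch, M.~P.~Murthy and L.~Szpiro, \emph{Zero cycles and the number of generators of ideals},
M\'em. Soc. Math. France \textbf{38} (1989), 51--74.

\bibitem{Boratynski}
M.~Boraty\'nski, \emph{A note on set-theoretic complete intersection ideals},
J. Algebra \textbf{54} (1978), 1--5.

\bibitem{CowsikNori}
R.~C.~Cowsik and M.~V.~Nori, \emph{Affine curves in characteristic $p$ are set theoretic complete intersections},
Invent. Math. \textbf{45} (1978), 111--114.

\bibitem{Ferrand}
D.~Ferrand, \emph{Courbes gauches et fibr\'es de rang $2$},
C. R. Acad. Sci. Paris S\'er. A \textbf{281} (1975), 345--347.

\bibitem{GilletSoule}
H.~Gillet and C.~Soul\'e, \emph{Intersection theory using Adams operations},
Invent. Math. \textbf{90} (1987), 243--277.

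\bibitem{Krishna}
A.~Krishna, \emph{Murthy's conjecture on $0$-cycles},
Invent. Math. \textbf{217} (2019), 549--602.

\bibitem{KrishnaSrinivas}
A.~Krishna and V.~Srinivas, \emph{Zero cycles on singular varieties},
Algebraic cycles and motives, Vol.~1, London Math. Soc. Lecture Note Ser. \textbf{343},
Cambridge Univ. Press, 2007, 264--277.

\bibitem{LyubeznikSurvey}
G.~Lyubeznik, \emph{A survey of problems and results on the number of defining equations},
Commutative algebra (Berkeley, 1987), Math. Sci. Res. Inst. Publ. \textbf{15}, Springer, 1989, 375--390.

\bibitem{Lyubeznik}
G.~Lyubeznik, \emph{The number of defining equations of affine algebraic sets},
Amer. J. Math. \textbf{114} (1992), 413--463.

\bibitem{MohanKumar}
N.~Mohan Kumar, \emph{On two conjectures about polynomial rings},
Invent. Math. \textbf{46} (1978), 225--236.

\bibitem{Murthy}
M.~P.~Murthy, \emph{Zero cycles and projective modules},
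Ann. of Math. (2) \textbf{140} (1994), 405--434.

\bibitem{Serre}
J.-P.~Serre, \emph{Sur les modules projectifs},
S\'eminaire Dubreil--Pisot \textbf{14} (1960/61), expos\'e 2.

\bibitem{SuslinCancellation}
A.~A.~Suslin, \emph{A cancellation theorem for projective modules over algebras},
Dokl. Akad. Nauk SSSR \textbf{236} (1977), 808--811.

\bibitem{SuslinSL}
A.~A.~Suslin, \emph{On the structure of the special linear group over polynomial rings},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977), 235--252.

\bibitem{Szpiro}
L.~Szpiro, \emph{Lectures on equations defining space curves},
Tata Institute of Fundamental Research, Bombay, 1979.

\bibitem{Tango}
H.~Tango, \emph{On morphisms from projective space $\mbP^n$ to the Grassmann variety $\mathrm{Gr}(n,d)$},
J. Math. Kyoto Univ. \textbf{16} (1976), 201--207.

\end{thebibliography}

\end{document}
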